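# Curvature, packing, and polyhedra

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every compact Alexandrov space is bi-Lipschitz homeomorphic to a finite polyhedron. Once the dimension, lower bounds for curvature and volume, and an upper bound for the diameter are fixed, finitely many polyhedra and one Lipschitz constant suffice. The polyhedron can be recognized from finitely many weighted packing radii.

A recognition theorem for manifolds with a lower curvature bound is usually proved in two steps. One classifies the Alexandrov spaces on which a metric invariant is extremal, as Grove and Markvorsen did for extents and packing radii [GM]. One then transfers their topology to nearby spaces by Perelman's stability theorem (cf. [P1, K2]). The second step gives no control of small distances. Nor does it show that the limit spaces, whose singular points may be dense, have a finite description.

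Here we show that, up to bounded distortion, a noncollapsed class contains only finitely many shapes, and that each is a polyhedron. The invariants behind the proof are the *weighted packing radii*
$$
\operatorname{pack}_c X=\max_{(x_1,\dots,x_q)}\ \min_{\alpha<\beta}\big(|x_\alpha x_\beta|-c_{\alpha\beta}\big),\qquad x_1,\dots,x_q\in X .
$$
For $c=0$ this is twice the $q$-packing radius of [GM].

## Spaces with finite models

Alexandrov spaces will be complete, of dimension $n\ge2$, and of curvature $\ge-1$. They may have boundary. Let $\mathcal A(n,D,v)$ be the compact class of those with diameter $\le D$ and volume $\ge v$. Polyhedra carry piecewise Euclidean metrics.

**Theorem A.** *Every compact Alexandrov space is bi-Lipschitz homeomorphic to a finite polyhedron. Given $n,D,v$, there are finitely many polyhedra and a constant $L$ such that each $X\in\mathcal A(n,D,v)$ is $L$-bi-Lipschitz homeomorphic to one of them.*

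This is more than a topological triangulation combined with local Lipschitz cone structures. The product of the $E_8$-manifold and a circle has both [Su], but it has no Lipschitz triangulation. Indeed, the links of one would be homotopy spheres [SS], and the Kirby–Siebenmann class would vanish. For the same reason, Theorem A shows that this class vanishes for compact Alexandrov spaces that are Lipschitz manifolds. It need not vanish for those that are only topological manifolds [GQ].

The triangulations can be chosen to converge with the spaces.

**Theorem B.** *Let $X_i\to X$ in $\mathcal A(n,D,v)$. There are a finite polyhedron $K$ and, for large $i$, bi-Lipschitz homeomorphisms $K\to X_i$ converging to one from $K$ to $X$. Their constants depend only on $n,D,v$.*

**Corollary C.** *Given $n,D,v$, there are $\varepsilon>0$, $L$, and finitely many weights $c$ with the following property. Two spaces in $\mathcal A(n,D,v)$ whose invariants $\operatorname{pack}_c$ differ by less than $\varepsilon$ are $L$-bi-Lipschitz homeomorphic to the same polyhedron.*

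Theorem B contains the Lipschitz form of the stability theorem, which Perelman announced without publishing a proof (cf. [K2, FMY]). That form was known for surfaces [BB] and for almost regular spaces [BGP]. In general the closest result is the Lipschitz homotopy stability of Fujioka, Mitsuishi and Yamaguchi [MY, FMY].

We cut $X$ into cells by spheres of widely different radii. To see that the cells are cones we need a uniform Lipschitz version of Perelman's fibration theorem.

A vector $v\in T_x$ *supports* a function $g$ if $d_xg\le-\langle v,\cdot\rangle$. Give $\mathbb R^k$ the maximum norm. A map $f=(f_1,\dots,f_k)$ on an open subset of $X$ is *$\varepsilon$-regular* if each $f_j$ is $1$-Lipschitz, $f_j''\le1$ along shortest paths, and at every point there are vectors $w,v_1,\dots,v_k$ of length $\le1$ such that
$$
df_j(w)\ge\varepsilon,\qquad v_j\text{ supports }f_j,\qquad df_m(v_j)\ge\varepsilon\quad(m\ne j).
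$$
We call $(X,f)$ a *pair*, and allow $k=0$. Convergence $(X_i,f_i)\to(X,f)$ means pointed convergence without collapse, through approximations $\theta_i:X\to X_i$, with $\varepsilon$ fixed and $f_i\to f$ locally uniformly on the domain of $f$. Rescaling a pair multiplies distances and $f$ by the same factor.

A *chart* between spaces mapped to $\mathbb R^k$ is a bi-Lipschitz open embedding commuting with these maps. An *$L$-chart* has constant $L$.

Write $cA$ for the cone over a compact metric space $A$, and $\bar cA$ for its unit part. Both are points if $A=\emptyset$. The empty space has depth $-1$. A space has *depth $\le d$* if it is locally bi-Lipschitz to open subsets of spaces $\mathbb R^m\times cA$, with $A$ compact of depth $\le d-1$. Spaces of finite depth are *tame*. They are locally compact and locally connected.

**Theorem D.** *Let $(X,f)$ be a pair and $x$ a point in the domain of $f$. There are $r,L>0$, a tame space $P$, and a compact subset of $\mathbb R^k\times P$ with the following property. If $(X_i,f_i)\to(X,f)$ and $x_i\to x$, then for large $i$ there is an $L$-chart $B(x_i,r)\to\mathbb R^k\times P$ with image in that compact set.*

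A point satisfying this conclusion is called *good*. The proof is a downward induction on $k$ and on a density built from packing radii. Regular maps, concave functions and thin tubes come from Perelman [P1, P2] (cf. [Pe, K2]). The decomposition by scales is modelled on the neck regions used in [LN].

## Regular maps

If $v$ supports $f_j$ at $x$, and $y$ is near $x$, the first variation formula gives
$$
d_x\big(\tfrac12|\cdot y|^2\big)(v)\ \ge\ f_j(y)-f_j(x)-\tfrac12|xy|^2. \tag{1}
$$
For concave $f_j$ the last term may be omitted.

A *cone pair* $(T,f)$ is a pair in which $T$ is a Euclidean cone with vertex $o$, and $f$ is everywhere defined, homogeneous and concave. Put $b_\xi=-\langle\xi,\cdot\rangle$. This function is concave, and
$$
\tfrac12|z,R\xi|^2=\tfrac12|z|^2+Rb_\xi(z)+\tfrac12R^2|\xi|^2 .
$$
Letting $R\to\infty$ in (1) with $y=R\xi$, we obtain
$$
db_\xi(v)\ge f_j(\xi)\quad\text{whenever $v$ supports $f_j$.}\tag{2}
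$$

**Lemma 1.** *Limits of $\varepsilon$-regular maps are $\varepsilon$-regular. If $f$ is $\varepsilon$-regular near $\bar B(x,r)$, then $f(B(x,r))\supset B(f(x),\varepsilon r/4)$. In particular $k\le n$.*

*Proof.* Work first in an approximating space. Fix $j$, $\sigma\in(0,1)$, and finitely many points $y$ near $x$. Let $c_y$ be the right side of (1). Consider those small $s\ge0$ for which some point $x_s$ satisfies
$$
|xx_s|\le(1+\sigma)s,\qquad f_m(x_s)\ge f_m(x)+(\varepsilon-\sigma)s\quad (m\ne j),
$$
$$
\tfrac12|x_sy|^2\ge\tfrac12|xy|^2+(c_y-\sigma)s-2s^2 .
$$
They form a closed set containing $0$. Any such $s$ can be increased slightly by moving from $x_s$ with velocity close to $v_j$. Hence all $s$ in an interval of definite length occur.

By compactness, such points exist in the limit space with $\sigma=0$, simultaneously for all nearby $y$. Let $v$ be a limit of $s^{-1}\log x_s$ as $s\to0$. Then $|v|\le1$ and $df_m(v)\ge\varepsilon$ for $m\neq j$. Letting $y\to x$ along shortest paths shows that $v$ supports $f_j$. The vector $w$ is obtained in the same way.

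Thus $(T_x,d_xf)$ is a cone pair. On a cone pair, given $|t|\le1$, maximize $\varepsilon^{-1}b_w-\frac12|\cdot|^2$ over $\{f\ge t\}$. Comparison with $w/\varepsilon$ shows that a maximum point $z$ exists and has $|z|\le3/\varepsilon$.

Suppose $f_j(z)>t_j$. Moving from $z$ along $v_j$ keeps the constraints. Testing the support inequality on the outward radial direction gives $d(\frac12|\cdot|^2)(v_j)\le-f_j(z)$. By (2) the maximized function then has derivative at least $1+f_j(z)>0$, which is impossible. So $f(z)=t$.

Back in $X$, it follows that an interior minimum of $|f-t|+\frac\varepsilon4|x\,\cdot|$ must have $f=t$. This gives the inclusion. ∎

A *companion* of $f$ is a concave $1$-Lipschitz function $g$ such that, for some $\varepsilon'>0$ and at every point of its domain,

(i) $g$ has a supporting vector $v$ with $|v|\le1$ and $df_j(v)\ge\varepsilon'$ for all $j$;

(ii) $dg(v)\ge\varepsilon'$ whenever $v$ supports some $f_j$.

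These conditions survive minima, addition of constants, and multiplication by numbers in $(0,1]$. They also survive convex combinations: for (i), take the corresponding point on a segment joining the two supporting vectors. The map $(f,g)$ is regular near any point at which all its components can be increased at once.

For a cone pair, let $\Sigma^+$ and $\Sigma^0$ be the sets of unit vectors on which all $f_j$ are positive and nonnegative, respectively. By concavity $\Sigma^+$ is dense in $\Sigma^0$.

**Lemma 2.** *Let $(T,f)$ be a cone pair.*

(a) *For $\xi\in\Sigma^+$, the function $b_\xi$ is a companion.*

(b) *For a nonempty open set $V\Subset\Sigma^+$ there is a strictly concave companion $g_V$ near $o$, with $g_V(o)=0$, whose differential at $o$ is a positive combination of functions $b_\xi$, $\xi\in V$.*

(c) *There is a strictly concave companion $g$ near $o$ with $g(o)=0$ and $g(z)\le-c|z|$ on $f^{-1}(0)$, where $c>0$.*

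*The functions in* (b) *and* (c) *lift to all nearby pairs as strictly concave companions, with uniform constants.*

*Proof.* In (a), condition (ii) is (2). For (i), take a limit of directions to $R\xi$ as $R\to\infty$.

For (b) we use Perelman's function. Let $\xi_1,\dots,\xi_N$ be a maximal $\delta$-separated subset of $V$, and take $s>0$ much smaller than all $f_j(\xi_\alpha)$. Put
$$
g_V=\frac1N\sum_\alpha\varphi(|\cdot,s\xi_\alpha|),\qquad \varphi(s)=0,\quad\varphi'(s)=\tfrac34,\quad\varphi''=-\Lambda .
$$
Lifts are obtained by lifting the points $s\xi_\alpha$. For small $\delta$ and large $\Lambda$, the function and its lifts are strictly concave on a ball of definite radius ([P2, 3.6]; cf. [K1], [FMY, §3]). On a smaller ball each $f_j$ increases at a definite rate along every shortest path to $s\xi_\alpha$. So each summand satisfies (i) and (ii).

For (c), take the minimum of finitely many $g_V$, chosen so that each point of $\Sigma^0$ is within $\pi/4$ of all of some $V$. ∎

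Suppose $f$ is concave and $g$ is a companion on an open set $\Omega$. We call
$$
K=\{x\in\Omega: f(x)=t,\ g(x)\ge a\}
$$
a *cap* if it is compact, $\max_Kg>a$, and all shortest paths between its points lie in $\Omega$. Put $\partial K=K\cap\{g=a\}$.

*The map $(f,g)$ is regular near each $x\in K$ at which $g$ is not maximal.* Indeed, move a maximum point slightly so that $f>t$ there, and follow a shortest path to it.

*If $g$ is strictly concave, its maximum point on $K$ is unique.* Given two, the same argument applied to their midpoint makes $(f,g)$ regular at either one. This contradicts the openness in Lemma 1.

## Bundles and small deformations

We use the following covering principle without further mention. If $h$ is an open embedding defined near a compact set $\bar B$, then $h(B)$ contains every connected set that meets it and misses $h(\partial B)$. Hence a chart close to the identity, or to an approximation, covers a definite neighborhood of the expected image.

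If $h$ is a compactly supported homeomorphism of a cone, put $h^\lambda(y)=\lambda h(y/\lambda)$ and $h^0=\mathrm{id}$ (the Alexander trick). Suppose $(t,y)\mapsto(t,h_t(y))$ is bi-Lipschitz, with uniformly bounded supports, and $\lambda(t)\in[0,1]$ is Lipschitz. Then $(t,y)\mapsto (t,h_t^{\lambda(t)}(y))$ is bi-Lipschitz too.

**Lemma 3.** *Let $f:T\to\Omega$ be a proper map to an open subset of $\mathbb R^k$. Suppose $T$ is covered by charts into products $\mathbb R^k\times P$, in which a given closed subset $\partial T$ is also a product.*

(a) *The pair $(T,\partial T)$ is bi-Lipschitz trivial over each compact convex subset of $\Omega$.*

(b) *Suppose each fiber $(K,\partial K)$ is bi-Lipschitz to $(\bar c\,\partial K,\partial K)$. Then a trivialization $Q\times A\cong\partial T|_Q$ over a compact set $Q$ extends to $Q\times\bar cA\cong T|_Q$.*

*Proof.* (a) Take a finite Lipschitz partition of unity $\chi_a$ subordinate to product charts. For small $u\in\mathbb R^k$, compose the homeomorphisms $(t,y)\mapsto(t+\chi_a(t,y)u,y)$ to obtain $\Phi^u$. Then
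$$
f(\Phi^uz)=f(z)+\sigma(z,u)u,
$$
where $\sigma$ is Lipschitz and $\sigma(z,0)=1$. Solving $\sigma(z,u)u=t$ by contraction gives maps that shift $f$ by $t$ and are Lipschitz in $(z,t)$. The same argument for $(\Phi^u)^{-1}$ gives their inverses. Compose these maps along segments.

(b) By coning, local trivializations can be made to extend the given one. Two of them differ by a family $h_t$ fixing $A$, and are patched by means of $h_t^{\lambda(t)}$. ∎

A construction $h\mapsto\hat h$ on charts close to the inclusion is *controlled* if the following hold. The closeness required of $h$ does not depend on its Lipschitz constant. The displacement of $\hat h$ tends to zero uniformly with that of $h$. The constant of $\hat h$ is bounded in terms of that of $h$.

The next lemma combines the methods of Edwards–Kirby [EK], Siebenmann [Si] and Sullivan [Su]. For manifolds see [TV], and for Lipschitz analogues of Siebenmann's theorems see [A]. We give a proof because this precise control is essential.

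**Lemma 4.** *Let $W$ be covered by charts into products of $\mathbb R^k$ with tame spaces. Let $K\subset U$, with $K$ compact and $U$ open, and let $N'$ be a neighborhood of a closed set $N$. There is a controlled construction that takes a chart $h:U\to W$, close to the inclusion and equal to it on $N'\cap U$, to a chart $\hat h$ of $W$ onto itself. It satisfies $\hat h=h$ on $K$, and $\hat h=\mathrm{id}$ on $N$ and outside $U$.*

*Proof.* Steps 1 and 2 are controlled, preserve Lipschitz dependence on parameters, and take the identity to the identity.

*Step 1: filling a hole.* Let $h$ be close to the inclusion on an annulus in a tame cone. In a suitably scaled logarithmic coordinate the annulus is $\Sigma\times(-4,3)$. Let $h[\alpha,\beta]$ be the conjugate of $h$ by a fixed bi-Lipschitz reparametrization that identifies $[1,2]$ with $[\alpha,\beta]$ and is a translation near both ends. The map
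$$
h[-3,-2]\circ h[-3,2]^{-1}\circ h
$$
equals $h$ near level $1$. Near level $2$ it is the translate of $h$ near level $-2$. Use it on $\Sigma\times[1,2]$, use $h$ on $\Sigma\times[-2,1]$, and repeat periodically toward the vertex. This extends $h|_{\Sigma\times[-2,1]}$ over the hole. Periodicity makes the extension bi-Lipschitz in the cone metric.

*Step 2: Sullivan's trick.* Let $V$ be a tame cone, with a homogeneous Lipschitz norm comparable to the distance from the vertex. Let $h$ be close to the inclusion on $B^j\times V$, and equal to it where $|v|\ge1$. We construct a homeomorphism equal to $h$ near $0\times V$ and supported in $\bar B^j\times\{|v|\le1+\delta\}$. For $j=0$, take $h$ itself.

For $j\ge1$ there is a closed hyperbolic $j$-manifold $Q$ (a circle if $j=1$) whose complement of a point immerses in $\mathbb R^j$ [Su, TV]. Immerse the complement of a small disc in $B^j$, with a base point sent to $0$. Lift $h$ through this immersion, and extend it by the identity where $|v|\ge1$. Only a box in $Q\times V$ is missing, and Step 1 fills it. Lift the result to a homeomorphism $G$ of $\mathbb H^j\times V$ with small displacement.

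Put $J(x,v)=(\iota(x),\sigma(x)v)$. Here $\iota:\mathbb H^j\to B^j$ is a diffeomorphism which agrees with the immersion near the base point, and with the Poincaré model outside a compact set. The smooth function $\sigma\in(0,1]$ is $1$ near the base point and $1-|\iota|^2$ outside a compact set.

On unit balls of $\mathbb H^j\times\{|v|\le3\}$, the map $J$ is a similarity of ratio $\sigma$ up to bounded distortion. Moreover $JGJ^{-1}$ moves points by a small multiple of $\sigma$, and is supported in $\{|v|\le(1+\delta)\sigma\}$. So it extends by the identity to the required map.

*Step 3: handles.* If the lemma holds for neighborhoods of $K_1$ and $K_2$, it holds for their union. One cuts off near $K_1$, replaces $h$ by $\hat h^{-1}h$, adds $K_1$ to $N$, cuts off near $K_2$, and composes. We may therefore take $W=\mathbb R^k\times\mathbb R^m\times cA$. By induction on depth, the lemma holds away from the axis $\mathbb R^k\times\mathbb R^m\times\{o\}$.

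Divide the axis into cubes so small that those meeting $K$ lie in $U$, and those meeting $N$ near $K$ lie inside $N'$. Add the latter to $N$. Treat the faces of the former in order of increasing dimension, adding each to $N$ in turn. It remains to treat a face $F=F_1\times F_2\subset\mathbb R^k\times\mathbb R^m$ with $F\cap N=\partial F$.

Shrink $F$ slightly and thicken it to a thin box missing $N$, so that $h$ is the identity near the part of the box over $\partial F$. Using the lemma away from the axis, make $h$ the identity near one level of the cone coordinate, without changing it near the axis or over $\partial F$. Redefine it to be the identity beyond that level and outside $F_2$.

Write $\mathbb R^m=\mathbb R^i\times\mathbb R^j$ with $F_2$ centered in $\mathbb R^i$. Then $h$ is a family $h_t$ as in Step 2, with $V=\mathbb R^i\times cA$. Apply Step 2, and then the Alexander trick with a function $\lambda(t)$ that is $1$ near $F_1$ and vanishes before $t$ leaves the box transversally to $F_1$. The result equals $h$ near $F$ and is supported in the box. ∎

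Lemma 4 allows us to *glue* charts. Let $h,h'$ be charts from open sets $U,U'\subset W$ into a pair. Suppose both are close to one map that is bi-Lipschitz up to a small additive error. For $V\Subset U$ and $V'\Subset U'$, cut off $h'^{-1}h$ near $\bar V\cap\bar V'$, obtaining $\hat h$. Then $h$ on $V$ and $h'\hat h$ on $V'$ form a chart on $V\cup V'$. This construction is controlled.

**Lemma 5.** *Let $(X_i,f_i)\to(X,f)$.*

(a) *If $x$ is good and $x_i\to x$, then $x_i$ is good for large $i$. In particular, a point is good if the vertex of its tangent pair is good.*

(b) *If all points of a compact set $K\subset X$ are good, then along a subsequence there are uniformly bi-Lipschitz charts $h_i$ from a neighborhood of $K$ into $X_i$, with $\sup|h_i\,\theta_i|\to0$.*

*Proof.* Part (a) is a diagonal argument, with the same $r,L,P$. For (b), the charts $\varphi_i$ of Theorem D subconverge to a chart $\varphi$ on $B(x,r)$. Take $\varphi_i^{-1}\varphi$ on $B(x,r/2)$, and glue finitely many of these. ∎

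## Packing density

For a compact space $A$ with a continuous map $f:A\to\mathbb R^k$, consider the numbers
$$
\max_{(y_1,\dots,y_q)}\ \min_{\alpha<\beta,\ \gamma,\ j}\big\{|y_\alpha y_\beta|-c_{\alpha\beta},\ f_j(y_\gamma)-c'_{j\gamma}\big\},
$$
where $q\ge2$ and the weights are rationals in $[-2,2]$. Enumerate them as $\operatorname{pack}_1,\operatorname{pack}_2,\dots$, and put $\Theta(A)=\sum2^{-m}\operatorname{pack}_m(A)$. We use this only when $\operatorname{diam}A\le2$ and $|f|\le1$.

**Lemma 6.** *Suppose $E:A\to A'$ decreases neither distances nor components of $f$. Then $\Theta(A)\le\Theta(A')$. If equality holds, $E$ is an isometry onto $A'$ and preserves $f$.*

*Proof.* The inequality holds term by term. In the case of equality all terms agree, so each finite configuration in $A'$ is dominated by one in $A$. By compactness there is a map $E':A'\to A$ with the same two properties. A noncontracting self-map of a compact metric space is a surjective isometry, all of whose points are recurrent. Apply this to $EE'$ and $E'E$. ∎

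For a pair, let $\Theta(x,r)$ be the value of $\Theta$ on $r^{-1}\bar B(x,r)$ with the map $(f-f(x))/r$. It is continuous under convergence.

If the curvature is nonnegative and $f$ is concave, contraction along shortest paths to $x$ satisfies the hypothesis of Lemma 6. So $\Theta(x,r)$ is then nonincreasing in $r$. In general this holds up to an error that tends to zero with the curvature and concavity bounds at the larger scale. Put $\Theta(x)=\lim_{r\to0}\Theta(x,r)$.

In a cone pair $Z$ we have $\Theta(z,r)\ge\Theta(o)$, as is seen by letting $r\to\infty$. The *spine* $S$ is the set of points $z$ at which equality holds for some $r$. By Lemma 6, $(Z,f-f(z))$ is a cone pair with vertex $z$ for every $z\in S$.

Compose dilations with reciprocal ratios about two vertices. The results are isometries that change $f$ by constants, and they show that the segment joining the vertices extends to a line. By the splitting theorem these isometries are translations along that line. Thus *$S$ is a Euclidean factor of $Z$, and $f(z+s)=f(z)+f(s)$ for $s\in S$.*

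## The critical cone

We now begin the proof of Theorem D. It is vacuous for $k>n$. Assume that it holds for $k+1$ and all $\varepsilon$, and fails for $k$ and some $\varepsilon$.

By Lemma 5(a), some cone pair has a vertex that is not good. Let $v$ be the volume of its unit ball. Let $\mathcal C$ be the compact class of $\varepsilon$-regular cone pairs whose unit balls have volume $\ge v$. Those with a bad vertex form a closed subset. Choose among them $(Z,f)$ with maximal density $\Theta_0=\Theta(o)$. We shall show that its vertex is good after all.

Call a point of a pair *high* if its tangent pair is in $\mathcal C$ and has density $>\Theta_0$. High points are good. All points of the tangent pair at a high point are high, and so are all points of $Z\setminus S$.

Suppose $\langle\xi,\eta\rangle<0$ for some $\xi,\eta\in\Sigma^+$. For a small neighborhood $V$ of $\xi$, the map $(f,g_V)$ and its lifts are uniformly regular near $o$. Then $o$ is good by induction. Hence we may assume
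$$
\langle\xi,\eta\rangle\ge0\quad\text{for all }\xi,\eta\in\Sigma^0. \tag{3}
$$
In particular $f$ is injective on $S$.

**Lemma 7.** *Let $K$ be a cap whose domain $\Omega$ carries a strictly concave companion. If $K\subset Z$, or if all points of $K$ are high, then $(K,\partial K)$ is bi-Lipschitz to $(\bar c\,\partial K,\partial K)$.*

*Proof.* First let $g'$ be another companion on $\Omega$. Suppose that $K'=K\cap\{g'\ge a'\}$ misses $\partial K$, and that $g'>a'$ somewhere on it. For $0<\lambda\ll c\ll1$, the companion
$$
u=\min\{g-a,\ c+\lambda(g'-a')\}
$$
cuts out $K$ and $K'$ in the fiber as $\{u\ge0\}$ and $\{u\ge c\}$. The map $(f,u)$ is regular below the maximum of $u$. By induction and Lemma 3(a), $K\cap\{u\le c'\}$ is a product for $c'$ slightly larger than $c$. Hence $(K,\partial K)\cong(K',\partial K')$.

Take $g'$ to be a strictly concave companion close to $g$. Its maximum on $K$ is attained at a unique point $x\notin\partial K$, and $K'$ can be made arbitrarily small. It follows that $K$ is equivalent to every small cap containing $x$ in its interior. So it suffices to find such caps that are cones.

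In a cone pair, the cap $\{f=0,\ g\ge-a\}$ given by Lemma 2(c) is a cone, since $g$ is Lipschitz and decreases at a definite rate along rays. This settles the case $x\in S$.

If $x$ is high, take this cap in its tangent pair and apply Lemma 5(b) to the blow-ups at $x$. We obtain charts respecting $(f,g)$ near the boundary of the cap, and charts respecting $f$ near the whole cap. Glue them, keeping the former. The result carries the cap onto its lift. ∎

**Lemma 8.** *There are a tame cone $F$ and a chart from $Z$ onto $\mathbb R^k\times F$ that commutes with dilations and turns translation by $s\in S$ into translation by $f(s)$.*

*Proof.* Let $g$ be the average of the functions $b_\xi$ over a fine finite net in $\Sigma^+$. By (3) it is negative on $\Sigma^0$. Lemma 1 gives $g(z)\le-c|z|+C|f(z)|$. It also shows that $M(t)=\max_{f=t}g$ is Lipschitz.

The function $u=M\circ f-g$ is homogeneous and invariant under $S$, and $\max\{|f|,u\}$ is comparable to $|z|$. Where $u>0$, the map $(f,g)$ is regular. By induction, $(f,u)$ is therefore a proper, locally trivial map there. Its fiber $A=\{f=0,\ u=1\}$ is tame, and possibly empty.

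Choose a complement $H$ of $f(S)$ in $\mathbb R^k$, with closed unit ball $B$. Lemma 3(a) gives
$$
\{f\in B,\ u=1\}\cong B\times A .
$$
Fibers over $\partial B$ miss $S$, so their points are good. Rescaling the function of Lemma 2(c) gives strictly concave companions on arbitrarily large balls. Thus Lemmas 7 and 3(b) extend the identification to
$$
\{f\in\partial B,\ u\le1\}\cong\partial B\times\bar cA .
$$
Extend by dilations to $f^{-1}(H)\cong H\times cA$, and then by translations in $S$.

The resulting homeomorphism is bi-Lipschitz on each of two closed pieces. In both spaces, points in different pieces can be joined through the common boundary at comparable total distance. So it is bi-Lipschitz. Take $F=cA$. ∎

We identify $Z$ with $\mathbb R^k\times F$. The next lemma produces charts with no bound on their constants.

**Lemma 9.** *Let $K\subset Z$ be compact and $\sigma,\eta>0$. Let $\theta:(Z,f)\to(Y,f')$ be a sufficiently accurate approximation, with $f'$ concave. If all points within $\sigma$ of $\theta(K)$ are high, there is a chart from a neighborhood of $K$ into $Y$ within $\eta$ of $\theta$.*

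*Proof.* The closeness needed for gluing does not depend on Lipschitz constants. So it suffices to treat a neighborhood of a point $z\in K$, chosen independently of $\eta$.

Lift the function of Lemma 2(c) from $T_zZ$ to a companion $g$ on a ball about $z$ of radius $<\sigma/2$, and from there to $g'$ on $Y$. Choose a small cube $Q$ centered at $f(z)$, and $a<g(z)$, so that the sets $\{f=t,\ g\ge a\}$ are caps well inside this ball for all $t$ near $Q$. Let $M(t)$ be the maximum of $g$ on such a cap. It is Lipschitz by Lemma 1.

The maximum points are unique. Hence, for small $s>0$, the tube
$$
T=\{f\in Q,\ g\ge M\circ f-s\}
$$
has fibers of diameter much less than $\eta$. Define $T'\subset Y$ by the same formula, with the same $M$.

The map $(f,g)$ and its lifts are uniformly regular near $\{f\in Q,\ a\le g\le M\circ f-s\}$. By induction and Lemma 5(b), an accurate $\theta$ is close on this set to a chart respecting $(f,g)$. That chart maps $\partial T$ onto $\partial T'$. By Lemmas 7 and 3 it extends to a fiberwise bi-Lipschitz homeomorphism $T\to T'$. The extension stays close to $\theta$ because the fibers are small. Since $Z$ and $Y$ are length spaces, the combined map is a chart near $z$. ∎

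## Necks

Since $o$ is not good, there are pairs $(X_i,p_i,f_i)\to(Z,o,f)$ such that $B(p_i,1/i)$ has no $i$-chart into the $i$-ball of $\mathbb R^k\times F$. Normalize $f_i(p_i)=0$ and rescale by factors tending slowly to infinity. It suffices to find, after this rescaling, uniform charts on balls of fixed radius.

We may assume that $\theta_i$ has error $\le1/R_i$ on $B(o,2R_i)$, where $R_i\to\infty$. We may also assume that the curvature is $\ge-R_i^{-3}$ and that $f_i''\le R_i^{-3}$.

For $x\in B(p_i,1)$, choose a shortest path to $\theta_i(R_i\xi)$ for each unit vector $\xi$. Let $\exp_x(t\xi)$ be its point at distance $t$ from $x$. Using the translations of $\mathbb R^k\times F$, put
$$
\bar x=(f_i(x),o),\qquad e_x(z)=\exp_x(z-\bar x).
$$
Given $\tau>0$, call $(x,r)$ *pinched* if $x\in B(p_i,1)$, $0<r\le1$ and $\Theta(x,r)\le\Theta_0+\tau$. Balls in $Z$ will now be taken in the maximum product metric $d$. It is $C$-bi-Lipschitz to the original metric for some $C\ge 1$.

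**Lemma 10.** *For each $\kappa>0$ there is $\tau>0$ such that the following holds for large $i$. Let $(x,r)$ and $(x',r')$ be pinched, and let $\max\{r,r'\}\le s\le1$.*

(a) *The map $z\mapsto\exp_x(sz)$ is an approximation from $(Z,f)$ to $(s^{-1}X_i,(f_i-f_i(x))/s)$, with error $\le\kappa$ for $|z|\le1/\kappa$.*

(b) *If $d(\bar x,\bar x')\le10s$, then $e_x$ and $e_{x'}$ are within $\kappa s$ of each other on $B(\bar x,10s)$.*

*Proof.* Argue by contradiction, with $\tau_i\to0$, and allow $s_i\le2$. Let $(Y,y)$ be a limit of the rescaled pairs based at $x_i$. Let $E$ be an ultralimit of the maps in (a).

By Toponogov's theorem and concavity, $E$ decreases neither distances nor $f$, and $|yE(z)|=|z|$. Pinching gives $\Theta(y,R)\le\Theta_0$ for $R\ge1$. By Lemma 6, $E$ is an isometry onto $Y$ preserving $f$. The same is true if a constant argument $z$ is replaced by any sequence $z_i\to z$. So the convergence is locally uniform, which proves (a).

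In (b), the ratio $|x_ix_i'|/s_i$ is bounded. Otherwise, apply the preceding paragraph at scale $|x_ix'_i|$. The points $x_i'$ then converge to a unit vector of $S$ annihilated by $f$, contrary to (3).

Identify $Y$ with $Z$ by $E$. Then $x_i'\to\zeta\in S$, and the maps $\exp_{x_i'}$ converge to an isometry taking $t\xi$ to $\zeta+t\xi'$, for some unit vector $\xi'$. Let $b$ be the limit of the rescaled distance functions from $\theta_i(R_i\xi)$, normalized to vanish at $x_i$. Monotonicity of comparison angles at $x_i$ gives $b\ge b_\xi$. Hence
$$
b(\zeta)-t=b(\zeta+t\xi')\ge b_\xi(\zeta)-t\langle\xi,\xi'\rangle\qquad(t>0).
$$
So $\xi'=\xi$, and the isometry is translation by $\zeta$. By Lemma 8, $e_{x_i}$ and $e_{x_i'}$ have the same limit. ∎

*End of the proof of Theorem D.* We choose small constants $\eta,\eta',\kappa,\tau$, in this order, depending only on $Z$ and $\mathcal C$. For large $i$ define the $1$-Lipschitz function
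$$
\rho(z)=\inf\{r+d(z,\bar x):(x,r)\text{ pinched}\}.
$$
For each fixed $r\le1$, $(p_i,r)$ is eventually pinched, so $\rho(o)\to0$. Put $r_0=1/(1000C)$ and $U=B(o,r_0)$.

For $z\in B(o,30r_0)$ with $\rho(z)>0$, choose a pinched $(x,r)$ with $r+d(z,\bar x)<2\rho(z)$, and put $e(z)=e_x(z)$. If $\rho(z)=0$, let $e(z)$ be the limit of $e_x(z)$ along a minimizing sequence. This limit exists by Lemma 10(b).

Let $z\in U$ and $s>0$, with $\rho(z)\le s\le10r_0$. Let $(x,r)$ be pinched with $r+d(z,\bar x)<2s$. Lemma 10(b) at scale $6s$ gives
$$
|e\,e_x|\le6\kappa s\quad\text{on }B(z,2s). \tag{4}
$$
Thus, on this ball and up to errors $O(\kappa s)$, the map $e$ is $C$-bi-Lipschitz and covers $B(e(z),s/C)$. Also $|e(o)p_i|\to0$.

Put $C_1=100C^2$ and $B_z=B(z,\rho(z)/C_1)$.

*Claim. There is $L$ such that, for large $i$ and every $z\in U$ with $\rho(z)>0$, the ball $2B_z$ has an $L$-chart into $X_i$ within $\eta'\rho(z)$ of $e$.*

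Suppose not, and take a sequence of counterexamples with $L\to\infty$. Let $x$ be the point used to define $e(z)$. Translate $\bar x$ to $o$, and rescale so that $\rho(z)=1$. A subsequence converges to a nonnegatively curved pair $Y$ with concave map. By volume comparison its tangent pairs lie in $\mathcal C$. We have $z\to z_\infty\in\bar B(o,2)$, and the maps $e_x$ yield an approximation $\theta:Z\to Y$ with error $O(\kappa)$.

Every point $y$ within $1/(8C)$ of $\theta(z_\infty)$ is high. Otherwise $\Theta(y,1/4)\le\Theta_0$, and so $(y_i,\rho(z)/4)$ is pinched for lifts $y_i$ of $y$. By Lemma 10(b), $y_i=e_{y_i}(\bar y_i)$ is close to $e_x(\bar y_i)$. Lemma 10(a) then gives $d(z,\bar y_i)<\rho(z)/2$. This contradicts the definition of $\rho$.

Lemma 9 now gives a chart into the high part of $Y$, defined near $\bar B(z_\infty,3/C_1)$ and within $\eta'/2$ of $\theta$. The required accuracy $\kappa$ is uniform, because these balls lie in finitely many slightly larger ones. It does not depend on $\tau$. Compose this one chart with the uniform charts from $Y$ to the rescaled $X_i$ given by Lemma 5(b). This contradicts $L\to\infty$ and proves the claim.

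Choose balls $B_z$ whose halves cover $U\cap\{\rho>0\}$, and whose doubles fall into $m$ disjoint families. By the doubling property, $m$ depends only on $Z$. Glue their charts one family at a time, shrinking $2B_z$ to $B_z$ in $m$ steps.

After a translation and a dilation, each gluing takes place in a fixed ball of $Z$. The compact set in Lemma 4 can be enlarged to one of finitely many, so all estimates are uniform. We obtain a map $h$ that is an $L'$-chart on each $B_z$ and satisfies $|h\,e|\le\eta\rho$. Here $L'$ is independent of $i$. Put $h=e$ where $\rho=0$. Then $f_ih=f$ on $U$.

If $d(z,z')<\rho(z)/(10C_1)$, both points lie in one of the balls. Otherwise (4), with $s=\max\{\rho(z),d(z,z')\}$, gives
$$
d(z,z')/2C\le|h(z)h(z')|\le2C\,d(z,z').
$$
So $h$ is uniformly bi-Lipschitz on $U$.

Finally, $h(\frac12\bar U)$ contains a ball of definite radius about $h(o)$. Suppose a point of such a ball lies at distance $s>0$ from this set, with nearest point $h(z)$. Then $z$ is interior to $\frac12U$. Since $h$ is open where $\rho>0$, we have $\rho(z)=0$. But (4) at scale $2Cs$ produces an image point at distance less than $s$.

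Thus $h^{-1}$ is a uniform chart on a ball of fixed radius about $p_i$. This contradiction proves Theorem D. ∎

## Cells

Fix a compact Alexandrov space $X$, and take $k=0$ in the definition of $\Theta$. For small $\tau>0$ we cover $X$ by balls in finitely many stages, indexed by integers $j$.

Let $Z_j$ be the set of points with $\Theta(x)\le j\tau$ that lie in no open ball of an earlier stage. Almost monotonicity makes $\Theta(x)$ lower semicontinuous, so $Z_j$ is compact. The balls of stage $j$ will cover $Z_j$. Hence $\Theta>(j-1)\tau$ on $Z_j$. By compactness we can choose $r_j\le\min\{\tau,\tau r_{j-1}\}$ such that
$$
|\Theta(x,r)-j\tau|\le2\tau\qquad(x\in Z_j,\ r\le r_j/\tau). \tag{5}
$$
The *centers* of stage $j$ form a maximal $r_j/2$-separated subset of $Z_j$. Each center $p$ receives a radius $\rho_p\in[r_j,2r_j]$, to be chosen below, and a *power function*
$$
\pi_p=(|\cdot p|^2-\rho_p^2)/2r_j .
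$$
We also take $r_j$ so small that earlier power functions which are all $\le20r_j$ in absolute value at some point have a common zero.

To study this construction, let $\tau\to0$ and rescale by $1/r_j$ about a center of any stage $j$. We call a limit $Z$ obtained in this way a *model*. By (5) and Lemma 6, a model is a cone. All centers of stage $j$ at bounded distance converge to points of its spine $S$. Their power functions become $\frac12(|\cdot p|^2-\rho_p^2)$, and the differences of these are affine.

Suppose $X_i\to Z$, and that distance functions from points $p_i$ converge, after subtracting constants. Call them *straight* at $z$ if the limit has slope $1$ along a segment with $z$ in its interior.

**Lemma 11.** *Let $x_i\to z$, and let finitely many distance functions be straight at $z$. The angles at $x_i$ between shortest paths to their defining points converge to the corresponding angles at $z$. In any limit of $(s_i^{-1}X_i,x_i)$ with $s_i\to0$, the normalized functions converge to affine functions of slope $1$ with these same angles.*

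*Proof.* Lift the upper end of the segment to $p_i^*$. The comparison angle of $p_i,p_i^*$ at $x_i$ tends to $\pi$. So the angles that any direction makes with the paths to $p_i$ and $p_i^*$ have sum $\le\pi+o(1)$. In either limit their sum is $\pi$. Angles are lower semicontinuous, so both converge.

In the second limit the two paths form a line, and the normalized function has slope $1$ along it. By the splitting theorem it is the coordinate along this line. ∎

The distance from a vertex is straight at every other point. Applying Lemma 11 at the scale of an earlier center, we see that earlier power functions which stay bounded become affine functions on a model. They therefore factor through $S$.

At $x\in X$, regard $\pi_p$ as having a gradient of length $|xp|/r_j$, opposite to a shortest path to $p$. The angles between such paths define a Gram matrix for any list of linear combinations of power functions. By Lemma 11, it converges to the Gram matrix of their differentials on the model.

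Order the centers, stage by stage. A *system* is a list, in this order, of one of the forms
$$
(\pi_q)_{q\in\omega\cup\sigma}\qquad\text{or}\qquad\big((\pi_q)_{q\in\omega},\ (\pi_p-\pi_{p_0})_{p\in\sigma\setminus\{p_0\}}\big).
$$
Here $\sigma$ is a set of centers of one stage $j$, with first element $p_0$, and $\omega$ is a set of centers of earlier stages. In the second form we require $|\sigma|\ge2$.

A system $u$ is *$c$-degenerate* if there is a point $x$, within $3r_j$ of each $p\in\sigma$, such that $|u(x)|\le cr_j$ and the Gram determinant at $x$ is $\le c$ for some choice of paths. We remove degeneracies by varying the radii, as in the sliver removal of [CDEFT].

**Lemma 12.** *There are constants $c_1,\dots,c_{n+1}>0$ such that, for all small $\tau$, the radii can be chosen so that no system of length $a\le n+1$ is $c_a$-degenerate.*

*Proof.* Fix small $c,\beta>0$. Let $u$ have last center $p$, of stage $j$. Suppose that the list $u'$ obtained by dropping its last function is empty or not $c$-degenerate. We claim that, for small $c'$ and $\tau$, the radii $\rho_p$ making $u$ $c'$-degenerate lie in two intervals of length $\beta r_j$.

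Otherwise there is a model with three distinct such radii for $c'=0$. For each of them, the last function vanishes at a point of $\{u'=0\}$ where $du'$ is independent and $du$ is dependent.

Write the model as $S\times Z'$. The set $\{u'=0\}$ is either $\Pi\times Z'$, with $\Pi$ an affine subspace of $S$, or a sphere in it centered on $\Pi$. In the first case the last function is affine or a squared distance from a point of $S$, up to constants. It has at most one critical value. In the second case it agrees on the sphere with an affine function, and has at most two. This proves the claim.

Now choose the radii in order. For small $\tau$, any $n+1$ earlier spheres with a common point would form a $c_{n+1}$-degenerate system, since a model has dimension $n$. So at most $n$ centers of earlier stages matter for a given $p$, by the choice of $r_j$. The number of centers of stage $j$ within $6r_j$ of $p$ is bounded in terms of $n$. Hence at most $N(n)$ systems ending at $p$ can be degenerate.

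Take $\beta=1/(4N)$, and use the claim to choose $c_1\gg\dots\gg c_{n+1}$. The excluded radii then fill at most half of $[r_j,2r_j]$. ∎

Given $x\in X$, let $j$ be the first stage at which $x$ lies in an open ball. The *label* of $x$ is $(\sigma,\omega)$. Here $\sigma$ consists of the centers of stage $j$ that minimize $\pi_p(x)$, and $\omega$ of the earlier centers with $\pi_q(x)=0$.

For each label that occurs, fix $p_0\in\sigma$ and define the *cell* $\Delta$ by
$$
\pi_p=\pi_{p_0}\ \ (p\in\sigma),\qquad \pi_q=0\ \ (q\in\omega),
$$
$$
\pi_{p_0}\le0,\qquad \pi_p\ge\pi_{p_0}\ \ (\text{other $p$ of stage }j),\qquad\pi_q\ge0\ \ (\text{other earlier }q).
$$
Let $\partial\Delta$ be the subset where some inequality is an equality. Then $\Delta\setminus\partial\Delta$ is the set of points with the given label.

A point of $\partial\Delta$ has either a larger label of the same stage, or a label $(\sigma',\omega')$ of a later stage with $\omega'\supset\sigma\cup\omega$. In both cases its whole cell lies in $\partial\Delta$. Thus $\partial\Delta$ is a union of cells.

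**Lemma 13.** *For small $\tau$, every pair $(\Delta,\partial\Delta)$ is bi-Lipschitz to $(\bar c\,\partial\Delta,\partial\Delta)$.*

*Proof.* Otherwise take counterexamples $\Delta_i$ with $\tau_i\to0$, and pass to a model $Z=S\times Z'$ based at $p_0$. Only boundedly many constraints matter. Their limits define a nonempty set
$$
\Delta=\{(s,y):s\in\Pi,\ |s-p_0|^2+|y|^2\le\rho_{p_0}^2\},
$$
where $\Pi\subset S$ is a convex polyhedron.

By Lemma 12, the constraints active at any point of $\Delta$ have independent differentials. So all the inequalities are strict at some point of $\Delta\cap S$. Radial projection from that point shows that $\Delta$ is bi-Lipschitz to the cone over $\partial\Delta$. It remains to map $\Delta$ onto $\Delta_i$.

Let $u=(u_1,\dots,u_a)$ be the constraints active at $z\in\Delta$, and let $u^i$ be the corresponding functions on the rescaled $X$. All components of $u$ are affine, except possibly $\pi_{p_0}$. Let $W\subset S$ be spanned by the gradients of the affine ones.

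Near $z$ we have $u=\Phi\circ f$, where $\Phi$ is a smooth local diffeomorphism and $f$ is chosen as follows. If $u$ is affine, take Busemann functions of $a$ independent, pairwise obtuse directions in $W$. Otherwise take the distances from the vertices of a large regular simplex in $p_0+W$, centered at the point nearest $z$. After multiplication by a small constant, $f$ lifts to uniformly regular maps $f_i$ made of distance functions.

Theorem D and Lemma 5(b) give uniform charts $h_i$ near $z$ with $f_ih_i=f$. By Lemma 11, the difference $\Phi^{-1}u^i-f_i$ tends to zero together with its Lipschitz constant. Indeed, each of its blow-up limits is a combination of affine functions whose Gram norm is zero. Hence, in a product chart at $z$, the map
$$
\psi_i(t,y)=\big(\Phi^{-1}u^ih_i(t,y),\ y\big)
$$
is a small Lipschitz perturbation of the identity. The charts $h_i\psi_i^{-1}$ respect $u$.

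Cover $\Delta$ by the domains of such charts, choosing balls on whose triples the inactive constraints do not vanish. Treat the active sets in order of decreasing size, with much smaller balls each time. Then a ball meets an earlier one only if all its active constraints are active for the earlier one.

Glue in this order, each time over the constraints of the new ball. The resulting bi-Lipschitz map preserves active constraints exactly. It preserves the signs of the others because it is close to the approximation, and its image contains $\Delta_i$. So it carries $(\Delta,\partial\Delta)$ onto $(\Delta_i,\partial\Delta_i)$, a contradiction. ∎

*Proof of Theorem A.* Triangulate the cells inductively, coning off the triangulation of $\partial\Delta$ by Lemma 13. This gives a homeomorphism from a finite polyhedron onto $X$ that is bi-Lipschitz on each simplex. Both are length spaces, and there are finitely many closed simplices. So the map and its inverse are Lipschitz.

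Now apply Theorem D and Lemma 5(b) with $k=0$ and $K=X$. The charts obtained are open and closed, hence onto. It follows that $X$ has a Gromov–Hausdorff neighborhood whose members are all bi-Lipschitz to $X$ with one constant. Finitely many such neighborhoods cover $\mathcal A(n,D,v)$. ∎

*Proof of Theorem B.* Every subsequence of the $X_i$ has a further subsequence with $L$-bi-Lipschitz triangulations $g_i$ by one polyhedron. By the Arzelà–Ascoli theorem we may assume that they converge to a triangulation $g$ of $X$. The maps $g_ig^{-1}:X\to X_i$ are $L^2$-bi-Lipschitz and asymptotic to $\theta_i$. Since the subsequence was arbitrary, such maps exist for all large $i$. Compose them with a fixed $L$-bi-Lipschitz triangulation of $X$. ∎

*Proof of Corollary C.* The functions $\operatorname{pack}_c$ are continuous on $\mathcal A(n,D,v)$, and they separate its points by the proof of Lemma 6. Let $\delta$ be a Lebesgue number of the cover used in Theorem A. By compactness, finitely many of these functions separate all pairs of spaces at distance $\ge\delta$ by a definite amount. ∎
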